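\documentclass[10pt]{article}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\def\C{\mathbb{C}}\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}
\def\A{\mathcal{A}}\def\T{\mathcal{T}}\def\U{\mathcal{U}}\def\ZZ{\mathcal{Z}}
\def\la{\lambda}\def\ii{\mathrm{i}}\def\ep{\varepsilon}
\def\p{Painlev\'{e}}
\def\PI{\hbox{\rm P$_{\rm I}$}}
\def\PII{\hbox{\rm P$_{\rm II}$}}
\def\PIV{\hbox{\rm P$_{\rm IV}$}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\begin{document}
\title{Generalized Freud Weights and the Irreducibility\\ of Higher Order \p\ Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
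\maketitle

\begin{abstract}
The polynomials orthogonal with respect to the weights
\[\exp\{-V(x)\},\qquad |x|^{2\la+1}\exp\{-V(x^2)\},\]
with $V$ a polynomial, give Hankel determinant solutions of two families of degenerate Garnier
systems. These systems have order $2g$ in $g$ variables, and for $g=1$ they are the second and
fourth \p\ equations. We prove a converse for every $g\ge2$ and all values of the parameters.
Apart from the Hankel solutions, and solutions with an apparent singularity which occur in the
second family when $\la\in\Z$, any distinct solutions are algebraically independent. It follows
that each of them is a new transcendental function. It cannot be expressed through linear
equations, abelian functions, \p\ transcendents, or any systems of order less than $2g$.
\end{abstract}

\section{Introduction}
Suppose that $w(x)$ is a positive weight on a real interval, with finite moments
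$\mu_k=\int x^kw(x)\,dx$. Its monic orthogonal polynomials obey the recurrence
\[xP_n(x)=P_{n+1}(x)+\alpha_nP_n(x)+\beta_nP_{n-1}(x),\qquad
\beta_n=\frac{\Delta_{n+1}\Delta_{n-1}}{\Delta_n^2},\]
where $\Delta_n=\det[\mu_{j+k}]_{j,k=0}^{n-1}$. When the weight is semi-classical, so that $w'/w$
is rational, the recurrence coefficients satisfy nonlinear difference equations in $n$, as found by
Shohat \cite{Shohat} and Freud \cite{Freud}. Fokas, Its and Kitaev \cite{FIK} and Magnus
\cite{Magnus} showed that, as functions of the parameters in the weight, they also satisfy
differential equations of \p\ type.

Clarkson and Jordaan \cite{CJ} treated the weight $x^\la\exp(-x^2+tx)$, and Clarkson, Jordaan and
Kelil \cite{CJK} its symmetrization, the generalized Freud weight $|x|^{2\la+1}\exp(-x^4+tx^2)$.
In both cases the recurrence coefficients are given by Wronskians of parabolic cylinder functions
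and lead to solutions of the fourth \p\ equation (\PIV)
\[\frac{d^2q}{dz^2}=\frac1{2q}\Big(\frac{dq}{dz}\Big)^2+\frac32q^3+4zq^2+2(z^2-k_1)q+\frac{k_2}q,\]
with $k_1$ and $k_2$ constants. These solutions are \emph{classical} in the sense of Umemura
\cite{Umemura}, meaning that they are built from rational functions by algebraic operations, linear
differential equations and abelian functions. The following theorem explains their place among all
solutions.

\begin{theorem}\label{thm:known}
A classical solution of \PIV\ is either rational or belongs to one of the one-parameter families of
parabolic cylinder function solutions. The same holds for the second \p\ equation \textup{(\PII)},
with Airy functions.
\end{theorem}
\begin{proof}See Noumi and Okamoto \cite{NO}, and Umemura and Watanabe \cite{UW}.\end{proof}

Now let $V$ be a polynomial of arbitrary degree, and consider the weights
\begin{equation}\label{weights}
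\exp\{-V(x)\},\quad \deg V=g+2,\qquad\qquad x^\la\exp\{-V(x)\},\quad \deg V=g+1.
\end{equation}
The symmetrization of the second is the generalized Freud weight $|x|^{2\la+1}\exp\{-V(x^2)\}$,
cf.~\cite{CJL,LTM}. Each weight leads to a nonlinear system of order $2g$ whose independent
variables are $g$ coefficients of $V$ \cite{BEH,Magnus}. These are degenerate Garnier systems, and
their restrictions to one variable give the second and fourth \p\ hierarchies of Gordoa, Joshi and
Pickering \cite{GJP}, see \cite{Koike}. Orthogonal polynomials account for only $g$ of the $2g$
constants of integration, and only for special parameters. This leaves two problems.
\begin{enumerate}
\item \textit{Classification problem:} Are there classical solutions other than those which come
from orthogonal polynomials?
\item \textit{Irreducibility problem:} Are the remaining solutions new functions, or can they be
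expressed through \p\ transcendents, systems of lower order, or one another?
\end{enumerate}

For the \p\ equations much is known. Nishioka \cite{Nish88} and Umemura \cite{Umemura} proved the
irreducibility of the first equation (\PI). The algebraic independence of distinct solutions was
proved by Nishioka \cite{Nish04} for \PI, and by Nagloo and Pillay \cite{NP} for several of the
other equations, including \PII\ and \PIV, with generic parameters; see also \cite{FN}. For Garnier
systems with $g\ge2$, classical solutions have been constructed \cite{Mazzocco,OK}, and Diarra and
Loray \cite{DL} have classified the \emph{algebraic} solutions in the irregular case. We know of no
counterpart of Theorem~\ref{thm:known} for any $g\ge2$. Its proofs examine invariant curves in a
plane, which are given by one polynomial, whereas for $g\ge2$ invariant varieties of every
codimension have to be excluded.

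In this paper we answer both questions for the systems attached to \eqref{weights}, for all
$g\ge2$. Call a solution \emph{special} if it comes from orthogonal polynomials, complex contours
being allowed, or if the associated linear equation has an apparent singularity at the origin. The
latter happens only for the second weight with $\la\in\Z$. Our main result,
Theorem~\ref{thm:main}, is that
\begin{quote}
\emph{any $r$ distinct solutions which are not special generate a field of transcendence degree
$2gr$ over the rational functions.}
\end{quote}
Neither the parameters nor the solutions are assumed to be generic.

In \S\ref{sec:sys} we define the systems and characterize the solutions given by orthogonal
polynomials. In \S\ref{sec:cross} we show that every solution which is not special has cross-ratio
coordinates of a particular kind. Such coordinates are due to Fock and Goncharov \cite{FG}, and
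their existence without our parity condition was studied by Allegretti and Bridgeland \cite{AB}.
In \S\ref{sec:wkb} we compute the cross-ratios for large values of the variables. This is the WKB
calculation of Gaiotto, Moore and Neitzke \cite{GMN}, see also \cite{BM}, applied to curves of the
type introduced by Boutroux \cite{Boutroux}. In \S\ref{sec:indep} we prove the main theorem and
deduce irreducibility. An algebraic relation between solutions gives, in the limit, a relation
between flat sections of the universal extension of a family of Jacobians, objects which go back to
Manin \cite{Manin}. We rule this out by a monodromy argument. Monodromy was used in a different way
by Cantat and Loray \cite{CL} to prove an irreducibility theorem for the sixth \p\ equation.

\section{Semi-classical weights and Garnier systems}\label{sec:sys}
\subsection{The Garnier systems}
Fix $g\ge1$ and $\la,\nu\in\C$. The two weights \eqref{weights} are treated together, by setting
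\[\text{case II:}\quad \sigma(z)=1,\ \ m=g+2,\ \ \la=0;\qquad\quad
\text{case IV:}\quad \sigma(z)=z,\ \ m=g+1.\]
For $t\in\C^g$ let $V(z)=z^m+t_gz^g+\dots+t_1z$, so that $\sigma V'$ has degree $g+1$. Consider the
linear equation
\begin{equation}\label{lax}
\frac{d\psi}{dz}=A(z)\psi,\qquad A=\frac1{\sigma}\mat abc{-a},
\end{equation}
with polynomials $a=-\tfrac12mz^{g+1}+\sum_{k\le g}a_kz^k$, $b=z^g+\sum_{k<g}b_kz^k$ and
$c=\sum_{k\le g}c_kz^k$ such that
\begin{equation}\label{det}
a^2+bc=\tfrac14(\sigma V')^2+\sigma\,(H-m\nu z^g)+\tfrac14\la^2
\end{equation}
for some polynomial $H=\sum_{k<g}H_kz^k$. Let $\A$ be the variety of all such pairs $(t,A)$.
The coefficients of $z^{2g+1},\dots,z^{g+1}$ in \eqref{det} determine $a_g,\dots,a_1$ and $c_1$.
The one remaining condition determines $c_0$ in case II, and is $a_0^2+b_0c_0=\frac14\la^2$ in case
IV. Hence $\A$ is the product of $\C^g$ and an irreducible rational variety of dimension $2g$.

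Put $\sigma_3=\operatorname{diag}(1,-1)$. By \eqref{det}, equation \eqref{lax} has a unique formal
solution
\begin{equation}\label{formal}
\widehat\Psi=G(z)\,z^{\nu\sigma_3}e^{-V\sigma_3/2},\qquad G=I+G_1z^{-1}+G_2z^{-2}+\cdots.
\end{equation}
The \emph{Garnier system} is the system of isomonodromy equations \cite{JMU}
\begin{equation}\label{garnier}
\frac{\partial A}{\partial t_j}=\frac{\partial B_j}{\partial z}+[B_j,A],\qquad
B_j=-\tfrac12\big(z^jG\sigma_3G^{-1}\big)_++\rho_j\sigma_3,\qquad 1\le j\le g,
\end{equation}
where $(\cdot)_+$ is the polynomial part and the scalar $\rho_j$ is chosen to keep $b$ monic. It is
given by $g$ commuting polynomial vector fields on $\A$. For $g=1$ it is equivalent to \PII\ or
\PIV. By the \emph{components} of a solution $A(t)$ we mean the $2g$ functions $b_k(t)$ and
$H_k(t)$, $0\le k<g$.

\subsection{The Stokes multipliers}
The following facts are standard, cf.~\cite{FIKN,JMU}. For $j\in\Z$, equation \eqref{lax} has a
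unique solution $\psi_j$ which, in the sector $|\arg z-\pi j/m|<3\pi/(2m)$, is asymptotic to the
first column of $\widehat\Psi$ if $j$ is even and to the second if $j$ is odd. It decays along
$\arg z=\pi j/m$ and depends holomorphically on $(t,A)$. Write $\ell_j=\C\psi_j$ and
$[j,k]=\det(\psi_j,\psi_k)$. Then
\begin{equation}\label{stokes}
[j,j+1]=(-1)^j,\qquad \psi_{j+1}=\psi_{j-1}+s_j\psi_j,\qquad
M\psi_j=e^{-(-1)^j2\pi\ii\nu}\psi_{j+2m},
\end{equation}
where $s_j$ are the Stokes multipliers and $(M\psi)(z)=\psi(ze^{-2\pi\ii})$. In case II we have
$M=I$, and in case IV the eigenvalues of $M$ are $e^{\pm\pi\ii\la}$. Note that $s_j=0$ if and only
if $\ell_{j-1}=\ell_{j+1}$, a condition which depends only on $j$ modulo $2m$.

\begin{lemma}\label{lem:iso}
There is a unique solution of \eqref{garnier} through each point of $\A$. It is meromorphic on
$\C^g$, and its Stokes multipliers are constant up to rescalings $s_j\mapsto\rho^{(-1)^j}s_j$.
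\end{lemma}
\begin{proof}
See \cite{JMU,Miwa}. We recall the argument, to show that it includes $\la\in\Z$. Start from
$(t^0,A^0)$, with potential $V^0$, and let $\Psi_j$ have columns $\psi_j$ and $\psi_{j+1}$, the even
index first. Define $Y^0=I$ for $|z|<1$, and $Y^0=\Psi_je^{V\sigma_3/2}z^{-\nu\sigma_3}$ for $|z|>1$
and $\pi j/m<\arg z<\pi(j+1)/m$. Seek $Y$ with the same jumps as $Y^0$ and with $Y\to I$ at
infinity. The jumps are entire in $t$, and tend to $I$ exponentially on the rays since
$\deg(V-V^0)<m$. The problem is solvable at $t^0$, so $Y$ is meromorphic in $t$ by the analytic
Fredholm theorem \cite{Zhou}. For $|z|>1$, the matrix $\Psi=Yz^{\nu\sigma_3}e^{-V\sigma_3/2}$ is
$\Psi_j$ multiplied on the left by an entire matrix of determinant one. Hence it has the same Stokes
multipliers, and $\Psi'\Psi^{-1}$, conjugated by a diagonal matrix to make $b$ monic, is the
required solution.
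\end{proof}

\subsection{The Hankel solutions}
Let $w=z^\kappa e^{-V}$, with $\kappa=\pm\la$. We call $\mu_k(t)$, $k\ge0$, a \emph{moment
sequence} for $w$ if the formal series $f=\sum\mu_kz^{-k-1}$ is such that
\begin{equation}\label{pearson}
\sigma w\,\frac{\partial}{\partial z}\Big(\frac fw\Big)\qquad\text{and}\qquad
w\,\frac{\partial}{\partial t_j}\Big(\frac fw\Big),\quad 1\le j\le g,
\end{equation}
are polynomials in $z$. The first condition is the Pearson recurrence, which leaves
$\mu_0,\dots,\mu_g$ free. The others say that $\partial\mu_k/\partial t_j=-\mu_{k+j}$, so $\Delta_n$
is the Wronskian in $t_1$ of $\mu_0$ and its first $n-1$ derivatives. The integrals
$\int x^kw(x)\,dx$, over any combination of contours which gives no boundary terms, form a moment
sequence. Any solution of the Pearson recurrence at $t^0$ extends to a moment sequence. Indeed the
recurrence gives $|\mu_k|\le C^{k+1}(k!)^{1/m}$, so the moment functional can be applied term by
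term to $x^k\exp(V^0-V)$.

There is a polynomial matrix $Y_n$ of determinant one with
\begin{equation}\label{fik}
Y_n\mat1f01=\{I+O(z^{-1})\}\,z^{n\sigma_3}
\end{equation}
if and only if $\Delta_n\ne0$, and its upper left entry is then $P_n$. This is the formal version
of the characterization in \cite{FIK}. Multiply \eqref{fik} on the right by $w^{\sigma_3/2}$. The
result $\widehat\Psi$ has the form \eqref{formal} with $\nu=n+\frac12\kappa$, and by
\eqref{pearson} the matrices $\sigma\widehat\Psi'\widehat\Psi^{-1}$ and
$(\partial\widehat\Psi/\partial t_j)\widehat\Psi^{-1}$ are polynomials. Whenever a diagonal
conjugation makes $b$ monic of degree $g$, we therefore obtain a solution of \eqref{garnier}. For
this solution, \eqref{lax} is the differential-difference equation of the polynomials and
$c_g=-m^2\beta_n$.

We call these solutions \emph{Hankel solutions}. We include those obtained in the same way from
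$w=z^\kappa e^{V}$, with rows and columns interchanged, for which $-\nu=n+\frac12\kappa$.

\begin{lemma}\label{lem:hankel}
A solution is a Hankel solution if and only if $s_j=0$ for all odd $j$, or for all even $j$.
\end{lemma}
\begin{proof}
By symmetry it is enough to match $w=z^\kappa e^{-V}$ with odd $j$. For such a Hankel solution the
first column of $\widehat\Psi$ is a true solution, so it equals every $\psi_{2j}$.

Conversely, suppose that all $\psi_{2j}$ are equal at some $t^0$. Then $z^{-\nu}e^{V/2}\psi_0$ is
single valued and tends to $(1,0)^T$ at infinity. The origin is at worst a regular singular point,
so $\psi_0=z^{\kappa/2}e^{-V/2}(p,q)^T$ with $\kappa=\pm\la$, where $p$ and $q$ are polynomials with
no common zero and $\deg p=n=\nu-\frac12\kappa$. Complete $(p,q)^T$ to a polynomial matrix $Y_n$ of
determinant one. Then $Y_n^{-1}Gz^{n\sigma_3}$ is unit upper triangular, and by adjusting the second
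column of $Y_n$ we can make its corner entry $f$ of order $z^{-1}$. Thus \eqref{fik} holds. The
first expression in \eqref{pearson} is a polynomial because $\sigma A$ is. Extending the
coefficients of $f$ to a moment sequence gives a Hankel solution with the given value at $t^0$.
\end{proof}

\begin{definition}\label{def:special}
A solution is \emph{special} if it is a Hankel solution or if, in case IV, the monodromy $M$ is
scalar.
\end{definition}

The second possibility means that the singularity at the origin is apparent, and it requires
$\la\in\Z$. Hankel solutions require $\nu+\frac12\la\in\Z$ or $\nu-\frac12\la\in\Z$.

\section{Cross-ratio coordinates}\label{sec:cross}
Put $L=2g+2$, so that $L=2m-2$ in case II and $L=2m$ in case IV. For $i\in\Z$ consider a convex
polygon with vertices labelled $i,i+1,\dots,i+L$. We call $(i,i+L)$ its \emph{long side}. A
triangulation $\T$ of this polygon is \emph{balanced} if it has a diagonal both of whose ends have
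parity opposite to that of $i$.

Let $\A_\T$ be the open subset of $\A$ on which $[j,k]\neq0$ for all sides and diagonals $(j,k)$ of
$\T$. Each of the $2g$ diagonals $e$ lies in a quadrilateral formed by two triangles. If its
vertices are $j_1<j_2<j_3<j_4$, we set
\[X_e=X_{j_1j_2j_3j_4}=\frac{[j_2,j_3][j_1,j_4]}{[j_1,j_2][j_3,j_4]}.\]
This defines a holomorphic map $X:\A_\T\to(\C^*)^{2g}$. By Lemma \ref{lem:iso}, a solution which
meets $\A_\T$ lies in $\A_\T$, and $X$ is constant on it.

\begin{lemma}\label{lem:inj}
The map $(t,X)$ is injective on $\A_\T$. Hence two points of $\A_\T$ with the same $X$ lie on the
same solution.
\end{lemma}
\begin{proof}
Let $A$ and $\tilde A$ have the same $t$ and $X$. Proceeding from triangle to triangle, we find a
linear map $\phi$ of determinant one between their solution spaces such that
$\phi\ell_j=\tilde\ell_j$ for $i\le j\le i+L$. By \eqref{stokes} there is a constant $\rho$ with
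\begin{equation}\label{match}\phi\psi_j=\rho^{(-1)^j}\tilde\psi_j\end{equation}
for these $j$. Note that $\psi_i$ and $\psi_{i+L}$ are independent. In case II, $\psi_{i+L+1}$ is
determined by its determinants with $\psi_{i+L}$ and $\psi_{i+L+2}=e^{\pm2\pi\ii\nu}\psi_i$. In case
IV, $\psi_i$ and $M\psi_i$ form a basis, $\phi M\psi_i=\tilde M\phi\psi_i$, and $M$ and $\tilde M$
have the same characteristic polynomial, so $\phi M=\tilde M\phi$. In both cases \eqref{match}
follows for all $j$.

The matrix $C(z)$ defined by $(\phi\psi)(z)=C(z)\psi(z)$ is therefore single valued and tends to
$\rho^{\sigma_3}$ at infinity. In case II it is entire. In case IV, since $M$ is not scalar, both
equations have fundamental solutions $K(z)z^{\la\sigma_3/2}z^S$ with $K$ holomorphic and invertible
at $0$. Here $S=0$ if $\la\notin\Z$, and otherwise we take $\la\ge0$ and
$S=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. The matrix $C_0$ of $\phi$ in these
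bases commutes with the monodromy, so it is diagonal if $\la\notin\Z$ and a polynomial in $S$
otherwise. Hence $C=\tilde Kz^{\la\sigma_3/2}C_0z^{-\la\sigma_3/2}K^{-1}$ is again entire. Thus
$C=\rho^{\sigma_3}$, and $A=\tilde A$ since $b$ and $\tilde b$ are monic. The last statement follows
from Lemma~\ref{lem:iso}.
\end{proof}

\begin{lemma}\label{lem:tri}
If $g\ge2$, every solution which is not special lies in $\A_\T$ for some balanced $\T$.
\end{lemma}
\begin{proof}
Give the vertex $j$ the colour $\ell_j$, and call a side or diagonal proper if its ends have
different colours. A polygon with proper sides and at least three colours has a triangulation by
proper diagonals. Indeed, some vertex has neighbours of different colours. If its removal leaves
three colours, we cut it off and use induction. Otherwise it is the only vertex of its colour, and
we join it to all the others.

Suppose that the lemma fails. Call $i$ \emph{open} if $\ell_i\ne\ell_{i+L}$, and let $n(i)$ be the
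number of nonzero multipliers among $s_{i+2},s_{i+4},\dots,s_{i+L-2}$. Let $i$ be open and let $s_k$
be one of these nonzero multipliers. The diagonal $(k-1,k+1)$ is proper, and any triangulation
containing it is balanced. So the polygon left after cutting off $k$ has only two colours, and the
colours of $i,\dots,i+L$ read
\begin{equation}\label{word}
(\mathsf{ab})^p\,\mathsf c\,(\mathsf{ab})^q,\qquad p,q\ge1,\quad p+q=g+1,\quad k=i+2p,
\end{equation}
with $\mathsf a,\mathsf b,\mathsf c$ distinct. In particular $n(i)\le1$ for every open $i$.

We next exclude \eqref{word}, in which $s_{k-1}s_{k+1}\ne0$. In case IV it gives
$M\mathsf a=\mathsf b$, so $M$ fixes neither $\mathsf a$ nor $\mathsf b$, and every index of parity
opposite to $i$ is open. But $n(k+3)\ge2$, since $L\ge6$. In case II the colour
$\ell_{i-1}=\ell_{i+L+1}$ differs from $\mathsf a$ and $\mathsf b$, so $i-1$ and $i+1$ are open. But
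$n(i+1)\ge2$ if $p\ge2$, and $n(i-1)\ge2$ if $q\ge2$. Hence $n(i)=0$ for every open $i$.

By Lemma \ref{lem:hankel} there are nonzero multipliers of both parities, and so there are at least
three colours. In case IV, $M$ fixes at most two of them, so some $i$ is open. Then $s_i$ is the
only nonzero multiplier of its parity, modulo $L$. This makes every index $i'$ of the other parity
open, and the equations $n(i')=0$ force all multipliers of that parity to vanish, a contradiction.

In case II the colours have period $2m$, so modulo $2m$ there are at least two nonzero multipliers
of each parity. If $s_j\ne0$ then $j+1$ is open, so the nonzero multipliers of the other parity are
exactly $s_{j-1}$ and $s_{j+1}$. Applying this to $j-1$ and $j+1$ gives $j-2\equiv j+2$ modulo $2m$,
which is false.
\end{proof}

\section{The asymptotics of the cross-ratios}\label{sec:wkb}
\subsection{The spectral curves}
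Let $\U$ be the set of $u=(t,H)\in\C^{2g}$ for which $Q_u=\frac14(\sigma V')^2+\sigma H$ has simple
zeros. For $u\in\U$ consider the compact curve of genus $g$ and the differential
\[\Sigma_u:\ v^2=Q_u(z),\qquad \omega=v\,dz/\sigma(z).\]
In case IV the origin is a branch point. In both cases $\omega$ has poles only at the two points at
infinity, and its residues are zero. A \emph{vanishing cycle} $\delta$ is the preimage of a simple
arc which joins two branch points and avoids the others. It defines the transvection
$T_\delta\gamma=\gamma+\langle\gamma,\delta\rangle\delta$ of $H_1(\Sigma_u,\Z)$.

\begin{lemma}\label{lem:curves}
\textup{(a)} The periods of $\omega$ are local coordinates on $\U$.
\textup{(b)} Every hyperelliptic curve of genus $g$ is isomorphic to some $\Sigma_u$.
\textup{(c)} For each vanishing cycle $\delta$, the monodromy group of the family over $\U$ contains
a positive power of $T_\delta$.
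\end{lemma}
\begin{proof}
(a) A derivative of $\omega$ has the form $(\frac12\sigma V'\dot V'+\dot H)\,dz/(2v)$. If it is
exact, it has an odd primitive with poles only at infinity, of order at most $g$. Such a function is
a polynomial multiple of $v$, which has poles of order $g+1$, so it is zero. Hence
$\dot V=\dot H=0$.

(b) Write the curve as $y^2=p(\xi)$, with $\deg p=2g+1$. The $m$th derivative of $p^{1/2}$ is
$p^{1/2-m}$ times a polynomial of degree $2gm$ which is prime to $p$. Let $\xi_0$ be a zero of this
polynomial and put $Q(z)=z^{2g+2}p(\xi_0+1/z)$. Then $\deg Q=2g+2$, $Q(0)=0$, and
$\sqrt Q\,dz/\sigma=z^{m-1}\sqrt{p(\xi_0+1/z)}\,dz$ has no residue at infinity. After multiplying
$Q$ by a constant, and translating $z$ in case II, we have $Q=Q_u$, where $\frac12V'$ is the
polynomial part of $\sqrt Q/\sigma$.

(c) By the proof of (b), $\U\times SL_2(\C)$ maps onto the space of sets of $2g+2$ points on the
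sphere. Under a dominant morphism of smooth irreducible varieties, the image of the fundamental
group has finite index. As $SL_2(\C)$ is simply connected, a loop in $\U$ realizes a power of the
half twist along the arc of $\delta$. This half twist acts on homology as $\pm T_\delta^{\pm1}$.
\end{proof}

The next lemma is the reason for considering balanced triangulations.

\begin{lemma}\label{lem:glue}
Let $\T$ be balanced. There is a point $u^0\in\U$ at which all periods of $\omega$ are imaginary,
with the following property. For the sides and diagonals $(j,k)$ of $\T$ there are disjoint paths
$\gamma_{jk}$, avoiding the branch points, along which $\omega$ is real, and whose ends go to
infinity with $\arg z\to\pi j/m$ and $\arg z\to\pi k/m$. The three paths of each triangle enclose
exactly one branch point.
\end{lemma}
\begin{proof}
We glue a flat surface from strips and half-planes, as in \cite{BS,HKK}. For each triangle take
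three half-lines issuing from a point, labelled by its vertices, so that each side corresponds to a
line made of two of them. Attach a half-plane for each side $(j,j+1)$. For each diagonal $e$ attach
a strip $\R\times[0,h_e]$ to the two lines belonging to $e$, matching the labels, with the centres
at $(0,0)$ and $(0,h_e)$. Attach a strip for the long side too. In case IV, fold its free edge onto
itself by $x\mapsto-x$. In case II, attach its free edge to one more triple of half-lines, which
carries two half-planes.

There are $2m$ half-planes in all. The resulting Riemann surface is $\C$, and the square of the
differential of the flat coordinate is a rational quadratic differential \cite{HKK,Strebel}. It has
simple zeros at the centres, a pole of order $2m+2$ at infinity and, in case IV, a simple pole at
the fold. We choose $z$ so that it is $\frac14m^2(z^{2m-2}+\cdots)\,dz^2$ and the end labelled $j$
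has direction $\pi j/m$. We place the origin at the pole in case IV, and at the mean of the zeros in
case II.

Let $\omega$ be a square root. The vertical segments joining the centres, and the fold, form a tree
through all the branch points. Hence all periods of $\omega$ are imaginary, including its integral
over a large circle. Along this circle $\operatorname{Im}\int\omega$ has no net change across a
half-plane, and changes by $(-1)^jh_e$ across the end labelled $j$ of a strip. So the residue
vanishes if the strips with two even ends and those with two odd ends have the same total width.
The long side is of one kind and, as $\T$ is balanced, some diagonal is of the other. We can
therefore choose positive widths with this property, and then $\omega^2=Q_{u^0}\,dz^2/\sigma^2$ for
some $u^0\in\U$. Take for $\gamma_{jk}$ a horizontal line in the corresponding strip or half-plane.
\end{proof}

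In case IV the path of the long side separates the origin from the other paths, so $\arg z$ is
defined continuously on all of them. For a diagonal $e$, the four paths of its quadrilateral, joined
near infinity, form a loop around two branch points. This loop lifts to a vanishing cycle
$\delta_e$. The corresponding arcs form a tree through all the branch points but one, so the $2g$
cycles $\delta_e$ are a basis of $H_1(\Sigma_u,\Z)$.

\subsection{The WKB approximation}
Call a divisor $D=\sum_{k=1}^g(q_k,v_k)$ on $\Sigma_u$ \emph{general} if the $q_k$ are finite and
distinct and all $v_k\ne0$. Such a divisor is the only effective divisor in its class. When $u$
varies slightly we move $D$ by keeping the $q_k$ fixed. Given $u=(t,H)$, a general $D$, a polynomial
$\eta$ of degree less than $g$ and a large $N>0$, put
\[Q^N=Q_u+N^{-1}\sigma\,(\eta-m\nu z^g)+\tfrac14N^{-2}\la^2,\qquad b=\prod_k(z-q_k).\]
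Let $a=-\frac12\sigma V'+O(z^{g-1})$ be the polynomial with $a(q_k)=-\sqrt{Q^N(q_k)}$, where the
root is close to $v_k$, and let $c=(Q^N-a^2)/b$. With $R=N^{1/m}$, the polynomials $R^{g+1}a(z/R)$,
$R^gb(z/R)$ and $R^{g+2}c(z/R)$ satisfy \eqref{det}. They define a point $A_N(u,D,\eta)$ of $\A$,
whose times and components are
\begin{equation}\label{scale}
R^{m-j}t_j,\qquad R^{g-k}b_k,\qquad R^{g+m-k}H_k+R^{g-k}\eta_k.
\end{equation}
Using the limit of $a$ as $N\to\infty$, define on $\Sigma_u$ the differential
\[\Omega(D,\eta)=\frac{\eta-m\nu z^g}{2v}\,dz-\frac b{2v}\,d\Big(\frac{v-a}b\Big)
=\frac{db}{2b}-\frac{dv}{2v}+\frac{\eta-m\nu z^g+a'-ab'/b}{2v}\,dz.\]
Its poles are simple. They lie at $D$, with residue $1$, and at the branch points and infinity, with
residues independent of $D$ and $\eta$.

\begin{lemma}\label{lem:wkb}
Let $\T$ be balanced and $u$ be close to $u^0$. For large $N$ the point $A_N(u,D,\eta)$ lies in
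$\A_\T$ and, with a suitable orientation of $\delta_e$,
\[X_e=-\exp\Big\{N\oint_{\delta_e}\omega+\oint_{\delta_e}\Omega(D,\eta)\Big\}\{1+O(N^{-1})\},\]
locally uniformly in $(u,D,\eta)$.
\end{lemma}
\begin{proof}
After rescaling $z$ and a diagonal conjugation, \eqref{lax} becomes
$\sigma\psi'=N\left(\begin{smallmatrix}a&b\\c&-a\end{smallmatrix}\right)\psi$. In this proof let
$v^2=Q^N$. A \emph{WKB solution} is $\exp(N\int v\,dz/\sigma)$ times an eigenvector for $v$ whose
derivative lies in the other eigenline. Explicitly, it is
\begin{equation}\label{wkb}
\exp\int\Big\{\frac{Nv}\sigma\,dz-\frac b{2v}\,d\Big(\frac{v-a}b\Big)\Big\}\cdot
\Big(1,\ \frac{v-a}b\Big)^T.
\end{equation}
The determinant of two WKB solutions for $v$ and $-v$ is constant. Eigenvectors normalized in this
way are holomorphic and nonzero away from the branch points, including at infinity. So there is a
WKB solution $\hat\psi_j$ which is asymptotic to $\psi_j$ as $z\to\infty$ near the direction
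$\pi j/m$.

Parametrize $\gamma_{jk}$ by arc length $\tau$, from $j$ to $k$. Since $Q^N/Q_{u^0}$ is uniformly
close to $1$ on this path, the branch of $\Lambda=(v/\sigma)\,dz/d\tau$ belonging to $\hat\psi_j$
has real part bounded below by a positive constant. Write
$\psi_j=\exp(N\int\Lambda\,d\tau)\,\Xi\,(y_1,y_2)^T$, where $\Xi$ is the matrix of normalized
eigenvectors. Then
\[y_1'=\theta_1y_2,\qquad y_2'=-2N\Lambda y_2+\theta_2y_1,\qquad
\theta_1,\theta_2=O\big((1+\tau^2)^{-1}\big),\]
with $(y_1,y_2)\to(1,0)$ as $\tau\to-\infty$. Integration gives $\sup|y_2|\le CN^{-1}\sup|y_1|$ and
$\sup|y_1-1|\le C\sup|y_2|$, so $(y_1,y_2)=(1,0)+O(N^{-1})$. The same applies to $\psi_k$. Therefore
$[j,k]=d_{jk}\{1+O(N^{-1})\}$, where $d_{jk}=\det(\hat\psi_j,\hat\psi_k)\ne0$ is computed along
$\gamma_{jk}$.

Label the vertices of the quadrilateral of $e$ by $1,2,3,4$. Continue $\hat\psi_1$ along
$\gamma_{12}$ and then $\gamma_{23}$. Comparing determinants with $\hat\psi_2$ shows that it becomes
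$-(d_{12}/d_{23})\hat\psi_3$. After the whole loop it is thus multiplied by
$d_{12}d_{34}/(d_{23}d_{41})=-X_e^{-1}\{1+O(N^{-1})\}$. The lemma follows on computing this factor
from \eqref{wkb} and expanding $\sqrt{Q^N}$ in powers of $N^{-1}$.
\end{proof}

In particular $\A_\T$ is not empty, so its complement is a nowhere dense analytic subset of $\A$.

\section{The algebraic independence of the solutions}\label{sec:indep}
\subsection{A necessary condition for an algebraic relation}
Let $J_u$ be the Jacobian of $\Sigma_u$. Let $E_u$ be the group of meromorphic differentials on
$\Sigma_u$ with simple poles and integer residues, modulo the differentials $df/f$. It is a
commutative algebraic group, the universal extension of $J_u$ \cite{CG,MM}. The residue divisor
gives a surjection $E_u\to J_u$, whose kernel is the space $H^{1,0}$ of holomorphic differentials.
Exponentiating periods gives an isomorphism of complex Lie groups
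\begin{equation}\label{char}
E_u\cong\operatorname{Hom}\big(H_1(\Sigma_u,\Z),\C^*\big)\cong(\C^*)^{2g}.
\end{equation}
As $\eta$ varies, $\Omega(D',\eta)-\Omega(D,0)$ runs through all differentials with simple poles and
residue divisor $D'-D$. Hence, for general $D$, the algebraic map
\begin{equation}\label{abel}
(D',\eta)\longmapsto\Omega(D',\eta)-\Omega(D,0)\in E_u,\qquad D'\text{ general},
\end{equation}
is an isomorphism onto a Zariski open set. A given point of $E_u$ lies in this set for all $D$
outside a proper subvariety.

\begin{proposition}\label{prop:mult}
Let $\T$ be balanced, and let $A^1,\dots,A^r$ be solutions in $\A_\T$ whose $2gr$ components are
algebraically dependent over $\C(t)$. Then $r\ge2$, and for every diagonal $e$ of $\T$ there are
integers $k_1,\dots,k_r$, not all zero, such that
\begin{equation}\label{mult}
\prod_{i=1}^rX_e(A^i)^{k_i}=1,\qquad\sum_{i=1}^rk_i=0.
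\end{equation}
\end{proposition}
\begin{proof}
Write the relation as $F=0$, with $F$ a nonzero polynomial in $t$ and the coefficients of $H^1$,
$b^i$ and $\eta^i=H^i-H^1$. Give $t_j$ the weight $m-j$, give $H^1_k$ the weight $g+m-k$, and give
$b^i_k$ and $\eta^i_k$ the weight $g-k$. Let $F_0(u;b^1,\dots,b^r,\eta^2,\dots,\eta^r)\ne0$ be the
part of highest weight, where $u=(t,H^1)$. For a general divisor $D^1$ and
$\ep=(\ep^2,\dots,\ep^r)\in E_u^{r-1}$, let $(D^i,\eta^i)$ be the preimage of $\ep^i$ under
\eqref{abel} with $D=D^1$, and let $b^i$ be the polynomial belonging to $D^i$. Substitution in $F_0$
gives a rational function $\Phi_u(D^1,\ep)$. It vanishes identically only if $F_0(u;\cdot)$ does.

\smallskip\noindent\textit{Step 1: passing to the limit.}
Let $\chi^i$ be the character with $\chi^i(\delta_e)=X_e(A^i)/X_e(A^1)$ for all $e$. By
\eqref{char}, $\chi=(\chi^2,\dots,\chi^r)$ is a point of $E_u^{r-1}$ for every $u$ in the universal
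cover $\widetilde\U$. We claim that
\begin{equation}\label{limit}\Phi_u(D^1,\chi)=0\end{equation}
whenever all the $D^i$ are general.

First let $u$ be close to $u^0$, with imaginary period vector $\Pi(u)=(\oint_{\delta_e}\omega)_e$.
Choose $n_N\in\Z^{2g}$ such that $N\Pi(u)-2\pi\ii n_N$ is bounded. By Lemma \ref{lem:curves}(a), the
equation $N\Pi(u_N(\xi))=2\pi\ii n_N+\xi$ defines points $u_N(\xi)\to u$, for $\xi\in\C^{2g}$. By
Lemma \ref{lem:wkb},
\[X_e\big(A_N(u_N(\xi),D^1,0)\big)\longrightarrow
-\exp\Big\{\xi_e+\oint_{\delta_e}\Omega(D^1,0)\Big\},\]
locally uniformly in $\xi$. The limit is a locally biholomorphic map onto $(\C^*)^{2g}$. Hence for
large $N$ there are points $u_N\to u$ with $X(A_N(u_N,D^1,0))=X(A^1)$.

Lemma \ref{lem:wkb} now shows that the maps $(D',\eta)\mapsto X(A_N(u_N,D',\eta))/X(A^1)$ converge
locally uniformly to the locally biholomorphic map \eqref{abel}. So for $i\ge2$ there are
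$(D^i_N,\eta^i_N)\to(D^i,\eta^i)$ with $X(A_N(u_N,D^i_N,\eta^i_N))=X(A^i)$. By Lemma \ref{lem:inj},
the $r$ points we have found are the values of $A^1,\dots,A^r$ at a common time, so $F$ vanishes at
them. Insert \eqref{scale}, divide by the highest power of $R$ and let $N\to\infty$. This gives
\eqref{limit}.

In the coordinates $\Pi$, these points $u$ form an open subset of $\ii\R^{2g}$. The left side of
\eqref{limit} is holomorphic on the set of $(u,D^1)$, $u\in\widetilde\U$, for which all the $D^i$
are general. This set is connected, being the complement of a proper analytic subset of a connected
manifold, so the claim follows. If $r=1$ it says that $F_0=0$. Therefore $r\ge2$.

\smallskip\noindent\textit{Step 2: monodromy.}
Suppose that \eqref{mult} has no solution for some $e$, and put $\delta=\delta_e$. Then the numbers
$\chi^i(\delta)$ are multiplicatively independent. Let $T_\delta^p$ belong to the monodromy group,
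with $p\ge1$. Continuing \eqref{limit} around the corresponding loop gives
\begin{equation}\label{orbit}
\Phi_u(D^1,\chi\theta^n)=0,\quad n\in\Z,\qquad\text{where}\quad
\theta^i(\gamma)=\chi^i(\delta)^{p\langle\gamma,\delta\rangle}.
\end{equation}
We show that $\theta$ generates a Zariski dense subgroup of $E_u^{r-1}$ for very general $u$, that
is, outside a countable union of proper analytic subsets of $\widetilde\U$. Then \eqref{orbit} gives
$F_0(u;\cdot)=0$ for all such $u$, a contradiction.

\smallskip\noindent\textit{Step 3: density.}
For a nonzero integer vector $k$, the character $\prod(\theta^i)^{k_i}$ has the form
$\exp(2\pi\ii\,c\,\langle\cdot,\delta\rangle)$ with $c\notin\Z$. Its image in $J_u$ is zero only if
$H^{1,0}(\Sigma_u)$ contains one of the countably many nonzero classes in
$c\,\langle\cdot,\delta\rangle+H^1(\Sigma_u,\Z)$. Now the classes $\xi$ which lie in
$H^{1,0}(\Sigma_u)$ for all $u\in\widetilde\U$ form a subspace invariant under monodromy. By Lemma
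\ref{lem:curves}(c) this subspace contains $\xi(\delta')\langle\cdot,\delta'\rangle$ for every
vanishing cycle $\delta'$. Since $H^{1,0}$ contains no nonzero real class, $\xi=0$. So for very
general $u$ the images of the $\theta^i$ in $J_u$ are independent over $\Z$.

There are hyperelliptic Jacobians of every genus with endomorphism ring $\Z$ \cite{Zarhin}. By Lemma
\ref{lem:curves}(b), $J_u$ has this property for some $u$, and hence for very general $u$. Every
proper algebraic subgroup of $J_u^{r-1}$ is then annihilated by a nonzero integer vector. Thus the
Zariski closure $\Gamma$ of the group generated by $\theta$ maps onto $J_u^{r-1}$, and
$E_u^{r-1}/\Gamma$ is a vector group. It is trivial by \eqref{char}, because there is no nonzero
holomorphic homomorphism from $\C^*$ to $\C$.
\end{proof}

\subsection{The main theorem}
\begin{theorem}\label{thm:main}
Let $g\ge2$, and consider the system \eqref{garnier} in case II or case IV, with any values of the
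parameters. If $A^1,\dots,A^r$ are distinct solutions, none of which is special, then their $2gr$
components are algebraically independent over $\C(t_1,\dots,t_g)$. Conversely, the components of a
special solution are algebraically dependent.
\end{theorem}
\begin{proof}
A Hankel solution is rational in $t$ and the $g$ ratios of $\mu_0,\dots,\mu_g$. The absence of
logarithms at the origin is an algebraic condition on $A$, and it fails on $\A_\T$. This proves the
converse.

For the first statement we use induction on $r$. The case $r=1$ follows from Lemma \ref{lem:tri}
and Proposition \ref{prop:mult}. Let $r\ge2$ and suppose that there is a relation $F=0$. Let $\A^r$
be the $r$-fold fibre product of $\A$ over $\C^g$, and let $\ZZ\subset\A^r$ be the Zariski closure
of the graph of $(A^1,\dots,A^r)$. It is irreducible, and its ideal is preserved by the vector
fields \eqref{garnier}. So the $r$ solutions through any point of $\ZZ$ remain in $\ZZ$ and satisfy
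$F=0$. By induction, each of the $r$ projections $\ZZ\to\A^{r-1}$ is dominant.

There are only finitely many different sets $\A_\T$. Hence $\ZZ$ has a dense, connected, smooth open
subset $\ZZ'$ on which these projections are submersions, and on which each of the $r$ factors is a
smooth point of every balanced $\A_\T$. By Proposition \ref{prop:mult} and Baire's theorem, each
coordinate $X_e$ of each balanced triangulation satisfies a fixed relation \eqref{mult} identically
on $\ZZ'$.

Triangulate the polygon $0,\dots,L$ by the diagonals $(0,3)$, $(3,5)$ and $(0,5),\dots,(0,L-1)$,
together with either $(0,2)$ or $(1,3)$. Both triangulations are balanced. The first has the
coordinates
\[x=X_{0123}=-(1+s_1s_2),\qquad y=X_{0235},\]
and the second has the coordinate $X_{0135}$. Since $[0,2][1,3]=[0,1][2,3]+[0,3][1,2]$, we have
$X_{0135}=y(1+x)$. Let $x_i$ and $y_i$ be the values on the $i$th factor. Differentiating the three
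relations \eqref{mult} gives, on $\ZZ'$,
\begin{equation}\label{three}
\sum_ik_i\frac{dx_i}{x_i}=0,\qquad\sum_il_i\frac{dy_i}{y_i}=0,\qquad
\sum_in_i\Big(\frac{dy_i}{y_i}+\frac{dx_i}{1+x_i}\Big)=0,
\end{equation}
where $k$, $l$ and $n$ are nonzero integer vectors with sum zero.

By Lemma \ref{lem:inj}, $(t,X)$ is a local coordinate system at smooth points of $\A_\T$. So if any
one index $i$ is omitted, the remaining forms $dx_i$ and $dy_i$ are linearly independent on $\ZZ'$.
It follows that no $k_i$, $l_i$ or $n_i$ is zero. It also follows that the spans of the $dx_i$ and
of the $dy_i$ each have dimension $r-1$ and meet only in zero. The last equation in \eqref{three}
therefore gives $\sum n_i\,dx_i/(1+x_i)=0$, and this must be proportional to the first. In
particular
\[\frac{n_1}{k_1}\,\frac{x_1}{1+x_1}=\frac{n_2}{k_2}\,\frac{x_2}{1+x_2}.\]
If $r\ge3$ this contradicts the independence of $dx_1$ and $dx_2$. If $r=2$ then $n_1/k_1=n_2/k_2$,
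so $x_1=x_2$.

The same argument applies to every polygon $j,\dots,j+L$. Thus the two factors have the same nonzero
products $s_js_{j+1}$ for all $j$. Their Stokes multipliers then differ by a rescaling
$s_j\mapsto\rho^{(-1)^j}s_j$, so their cross-ratios agree. By Lemma \ref{lem:inj} the two factors
are equal on $\ZZ'$, and hence on $\ZZ$. This contradicts $A^1\ne A^2$.
\end{proof}

\subsection{Irreducibility and the classical solutions}
By a differential field we mean a field of meromorphic functions on a domain in $\C^g$ which
contains $\C(t)$ and is closed under all $\partial/\partial t_j$. We write $K(A)$ for the field
generated over $K$ by the coefficients of $a$, $b$ and $c$. The next result is the analogue, in
order $2g$, of the property of \PI\ established in \cite{Nish88,Umemura}.

\begin{theorem}\label{thm:min}
Let $g\ge2$, let $A$ be a solution which is not special, and let $K$ be any differential field. Then
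the transcendence degree of $K(A)$ over $K$ is $0$ or $2g$.
\end{theorem}
\begin{proof}
Suppose that it is $k$, with $0<k<2g$. Let $f_1,\dots,f_p$ generate the ideal of polynomials over
$K$ which vanish at $A$. This ideal is preserved by differentiation along \eqref{garnier}, so the
derivatives of the $f_i$ are combinations of the $f_i$. So are the equations of $\A$, and so is some
nonzero polynomial $F=\sum_{j=1}^r\phi_jM_j$, where $\phi_j\in K$ and the $M_j$ are distinct
monomials in the components.

All the coefficients involved, with those of $A$, generate a countable field over $\mathbb Q$.
Choose a point $t^0$ at which all its elements are holomorphic. Evaluation at $t^0$ embeds this
field in $\C$, so the equations $f_i=0$ define at $t^0$ a variety of pure dimension $k>0$ through
$A(t^0)$. Take $r$ distinct points of it close to $A(t^0)$. The solutions $A^1,\dots,A^r$ through
them are not special, since by Lemma \ref{lem:hankel} this is an open condition. Along each of them
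the $f_i$ satisfy a homogeneous linear system with zero initial values, so $F$ vanishes. Hence
$\det[M_j(A^i)]_{i,j=1}^r=0$, contrary to Theorem \ref{thm:main}.
\end{proof}

Call a function \emph{reducible} if it belongs to the last field of a chain of differential fields
\[\C(t)=K_0\subset K_1\subset\dots\subset K_p,\]
in which each extension either is strongly normal \cite[Chapter VI]{Kolchin} or has transcendence
degree less than $2g$. The first kind of step covers the solution of integrable linear systems of
any order and substitution in abelian functions, so classical functions are reducible. The second
covers algebraic equations, integrable nonlinear systems of order less than $2g$ and, for $g\ge2$,
the substitution of a known function in a \p\ transcendent.

\begin{corollary}\label{cor:irr}
Let $g\ge2$. If the solution $A$ is not special, then no element of $\C(t)(A)$ outside $\C(t)$ is
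reducible. In particular, in case II, and in case IV with $\la\notin\Z$, the classical solutions of
\eqref{garnier} are exactly the Hankel solutions.
\end{corollary}
\begin{proof}
By Theorem \ref{thm:main}, $\C(t)(A)$ is the function field of $\A$, which is purely transcendental
over $\C(t)$. So if $K_p$ contains such an element, $K_p(A)$ has transcendence degree less than $2g$
over $K_p$, and $A$ is algebraic over $K_p$ by Theorem \ref{thm:min}. Let $j\ge1$ be the least index
for which $A$ is algebraic over $K_j$. Then $K_{j-1}(A)$ has transcendence degree $2g$ over
$K_{j-1}$, so $K_j/K_{j-1}$ is strongly normal.

Some coefficient of the minimal polynomials of $A$ over $K_j$ is transcendental over $K_{j-1}$. Its
orbit under the differential Galois group is infinite, since the fixed field of this group is
$K_{j-1}$. Extending the automorphisms to the algebraic closure of $K_j$, we obtain infinitely many
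distinct solutions which are algebraic over $K_j$. Any finite number of them are meromorphic
functions on a smaller domain. Each has algebraically independent components, as $A$ does, so none
is special. By Theorem \ref{thm:main}, $K_j$ has infinite transcendence degree over $\C(t)$, which is
false.

Finally, Hankel solutions are classical because $\mu_0,\dots,\mu_g$ satisfy a linear system.
\end{proof}

\begin{remarks}\mbox{}
\begin{enumerate}
\item If $\nu\notin\Z$ in case II, or if none of $\la$ and $\nu\pm\frac12\la$ is an integer in case
IV, there are no special solutions. The results then apply to every solution.
\item The hypothesis $g\ge2$ is needed. The equations \PII\ and \PIV\ have rational solutions which
are not Hankel solutions, such as $q=-\frac23z$ for \PIV. Correspondingly, for $g=1$ the colouring
of period three violates Lemma~\ref{lem:tri}.
\end{enumerate}
\end{remarks}

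\section{Conclusion}
We have shown that, for $g\ge2$ and in the absence of an apparent singularity, the Wronskians formed
from the moments of the weights \eqref{weights} give all the classical solutions of the associated
Garnier systems. Every other solution is irreducible, and distinct ones are algebraically
independent.

These results concern solutions as functions of all $g$ variables. They do not classify the
restrictions to particular lines, on which reductions can occur. For example, the even quartic
weights form a line in case II with $g=2$, and on this line the solutions with the same symmetry are
governed by \PIV. It would be interesting to find all such reductions. It would also be interesting
to treat weights with several algebraic singularities, for which the algebraic solutions in
\cite{DL} suggest that the counterpart of Lemma~\ref{lem:tri} needs more care.

\end{document}
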